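\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Norm}{Norm}

\begin{document}

\title[Hyperbolic-by-cyclic groups]{Quadratic isoperimetric inequality for all hyperbolic-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract}: We prove that the mapping torus of every automorphism of every hyperbolic group satisfies a quadratic isoperimetric inequality. We also determine the Dehn function of the mapping torus when the group is hyperbolic relative to virtually abelian subgroups.

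\section{Introduction}

The Dehn function $\delta_\Gamma$ of a finitely presented group $\Gamma$ records how many relators may be needed to reduce a null word of length $n$ to the empty word. It is linear when $\Gamma$ is hyperbolic and at least quadratic otherwise \cite{Gr}. For a class of groups with non-hyperbolic members, a quadratic isoperimetric inequality is therefore the best possible.

The mapping tori $M_\varphi=G\rtimes_\varphi\Z$ of automorphisms of hyperbolic groups form such a class. If $G$ is a surface group, then $M_\varphi$ is automatic, so its Dehn function is at most quadratic \cite{Ep}. For free groups, the quadratic bound is due to Macura \cite{Ma} when $\varphi$ grows polynomially, and to Bridson and Groves \cite{BG} in general. Ghosh \cite{Gh} later deduced the general case from the polynomial one using relative hyperbolicity. Sun \cite{Sun} obtained the bound for hyperbolic groups that are torsion-free and one-ended, and asked the following.

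\begin{question}[{\cite[Question 1.1]{Sun}}]
Is $\delta_{M_\varphi}$ at most quadratic for every hyperbolic group $G$ and every $\varphi\in\mathrm{Aut}(G)$?
\end{question}

We show that the answer is yes.

\begin{theorem}\label{main}
For every automorphism $\varphi$ of a hyperbolic group $G$, the group $M_\varphi$ satisfies a quadratic isoperimetric inequality. Its Dehn function is quadratic if it contains $\Z^2$, and linear otherwise.
\end{theorem}

The linear case is due to Dahmani, Krishna and Mutanguha \cite{DKM}. Torsion has to be treated directly: a recent preprint \cite{OAI} constructs a hyperbolic group that is not residually finite, and by \cite{KW} this yields one that is not virtually torsion-free.

The proof works for relatively hyperbolic groups. Let $G$ be finitely generated and hyperbolic relative to a finite family $\PP$ of infinite subgroups. We say that $\varphi$ \emph{preserves} $\PP$ if it permutes the conjugacy classes of these subgroups. The normalizer $M_P$ of $P\in\PP$ in $M_\varphi$ is then a mapping torus of $P$.

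\begin{theorem}\label{abelian}
Suppose that $\PP$ is non-empty and consists of virtually abelian groups, and that $\varphi$ preserves $\PP$. Then
\[\delta_{M_\varphi}\simeq\max_{P\in\PP}\delta_{M_P}.\]
\end{theorem}

The right side is known. The group $M_P$ is virtually $\Z^k\rtimes_A\Z$. If every eigenvalue of $A$ is a root of unity, its Dehn function is $n^{c+1}$, where $c$ is the size of the largest Jordan block, and otherwise it is exponential \cite{BGe,BP}. Virtually cyclic groups can be removed from $\PP$, after which every automorphism preserves $\PP$. So the two theorems cover, in particular, all automorphisms of toral relatively hyperbolic groups. The case $G=\Z^2*\Z$ is due to Pueschel and Riley \cite{PR}.

For other peripheral subgroups the formula can fail. Call $f\colon[1,\infty)\to[1,\infty)$ a \emph{gauge} if $f(x)/x$ is non-decreasing.

\begin{theorem}\label{general}\leavevmode
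\begin{enumerate}
\item Suppose that $\varphi$ preserves $\PP$ and that finite subgroups of $G$ have finitely generated normalizers (for example, $G$ is torsion-free). If $f$ is a gauge and each $M_P$ is finitely presented with $\delta_{M_P}\preceq f$, then $\max_P\delta_{M_P}\preceq\delta_{M_\varphi}\preceq nf(n)$.
\item There are a finitely generated torsion-free nilpotent group $P$ and an automorphism $\varphi$ of $P*\Z$ with $\varphi(P)=P$ such that $\delta_{M_P}\simeq n^2$ but $\delta_{M_\varphi}\succeq n^{13/6}$.
\end{enumerate}
\end{theorem}

The strategy is to assemble $M_\varphi$ from simpler groups by repeatedly forming graphs of groups. For one-ended groups we use the JSJ decomposition \cite{GL15}, refined by Nielsen--Thurston theory as in \cite{DK}. For free products we follow the induction on free factor systems of \cite{DL,DK,AGH}, and a tree of cylinders \cite{GL11} reduces splittings over finite groups to this case. The difficulty is that the obvious area estimate for a graph of groups loses a factor of $n$ at each stage. We avoid this by proving a stronger inequality, which says that long thin quadrilaterals with two vertical sides have small area. Our main tool, Proposition~\ref{comb}, shows that this inequality survives each stage with no loss. The idea of controlling Dehn twists through hyperbolicity relative to the edge groups appears in \cite{Sun}. We do not use the isoperimetric inequalities of \cite{Ma,BG,Sun}.

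Section~\ref{prelim} collects the results that we quote. Section~\ref{quad} introduces the stronger inequality, and Section~\ref{oper} shows that it is preserved by operations on graphs of groups. The three theorems are proved in Section~\ref{proofs}.

\section{Preliminaries}\label{prelim}

\subsection{Dehn functions}

A word is \emph{null} if it represents the identity. We write $|w|$ for the length of a word and $\Area(w)$ for the area of a null word. The \emph{cost} of replacing $w$ by a word $w'$ for the same element is $\Area(w'w^{-1})$. We write $f\preceq g$ if $f(n)\le Cg(Cn+C)+Cn+C$ for some $C$, and $f\simeq g$ if $f\preceq g\preceq f$. Throughout, $C\ge1$ is a constant that may change from line to line. It may depend on groups, presentations and elements fixed in advance, but never on the word being filled.

We need two facts on nilpotent groups. First, a finitely generated nilpotent group of class at most $c$ has Dehn function $\preceq n^{c+1}$ \cite{GHR}. Second, suppose that such a group has the form $V\rtimes\Z^l$ with $V$ free abelian. Let $W_1=V\otimes\mathbb R$, and for $j\ge2$ let $W_j\subseteq W_1$ be the span of the $j$-th term of the lower central series. Choose complements $W_j=V_j\oplus W_{j+1}$, and let $x_j$ denote the $V_j$-component of $x$. By \cite{Gu}, the word length of $x\in V$ is comparable to
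\begin{equation}\label{box}
\max_{1\le j\le c}\|x_j\|^{1/j}.
\end{equation}

\subsection{Relatively hyperbolic groups}

We use the definition of \cite{O1}: a finite relative presentation with linear relative Dehn function. In the next lemma the family may be empty and may contain finite groups.

\begin{lemma}\label{RH}
Let $H$ be finitely generated and hyperbolic relative to $H_1,\dots,H_m$, and let $\E=\bigsqcup_iH/H_i$. Each $H_i$ has a finite generating alphabet $Y_i$. For a finite generating alphabet $Y\supseteq\bigsqcup_iY_i$ of $H$, there is a constant $L$ such that the following hold.
\begin{enumerate}
\item Suppose that $u_0c_1u_1\cdots c_ku_k=1$, where the $u_j$ are words over $Y$ and $c_j\in H_{i_j}$. If the $k$ points $u_0c_1\cdots u_{j-1}H_{i_j}$ of $\E$ are distinct, then $\sum_j|c_j|_{Y_{i_j}}\le L(k+\sum_j|u_j|)$.
\item A null word $w$ over $Y$ is freely equal to a product of conjugates of null words of total length at most $L|w|$, each of which has length at most $L$ or is a word over a single $Y_i$.
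\item Two distinct points of $\E$ have finite common stabilizer.
\item If $g\in H$ has infinite order and is not conjugate into any $H_i$, then $g$ lies in a two-ended subgroup $E(g)$ such that $H$ is hyperbolic relative to $H_1,\dots,H_m,E(g)$.
\end{enumerate}
\end{lemma}

Finite generation, (1) and (3) are Proposition 2.29, Lemma 2.27 and Proposition 2.36 of \cite{O1}, and (4) is proved in \cite{O2}. For (2), regard all letters of $Y$ as non-peripheral and take a relative van Kampen diagram of minimal type for $w$. It has at most $C|w|$ non-peripheral cells, and each edge of a peripheral cell lies on one of them \cite[Section 2.2]{O1}. Now replace each of the finitely many peripheral letters in the relators by a word over the corresponding $Y_i$.

\begin{lemma}[{\cite[Section 1]{Si}}]\label{proj}
Let $G$ be finitely generated and hyperbolic relative to $\PP$, let $P\in\PP$, and let $\pi\colon G\to P$ be a closest point projection. Then $\pi$ is coarsely Lipschitz. Given quasi-geodesic constants, there are $D$ and $D'$ such that every continuous quasi-geodesic from a point $g$ to $P$ first enters the $D$-neighborhood of $P$ within distance $D'$ of $\pi(g)$.
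\end{lemma}

\subsection{Mapping tori}

We use the convention $M_\varphi=\langle G,t\mid t^{-1}gt=\varphi(g)\rangle$. A \emph{height function} on a group $\Gamma$ is a non-zero homomorphism $h\colon\Gamma\to\Z$. It makes $\Gamma$ a mapping torus of $\ker h$. On $M_\varphi$ we take $h(G)=0$ and $h(t)=1$. An element $s$ is \emph{vertical} if $h(s)\neq0$. A subgroup containing a vertical element is given the restricted height function. The finite index subgroups $\Gamma^{(k)}=h^{-1}(k\Z)$, $k\geq 1$, are the mapping tori of the powers of the automorphism.

Suppose that $\Gamma$ acts on a set in which $\ker h$ has finitely many orbits. Then the stabilizer of each point $x$ contains a vertical element, since for vertical $s$ two of the points $s^ix$ lie in one orbit of $\ker h$. We use this without further mention.

\subsection{Splittings}

Let $G$ be finitely generated and hyperbolic relative to a finite, possibly empty, family $\PP$ of infinite subgroups. Their conjugates are the \emph{peripheral subgroups}. We call $G$ \emph{relatively one-ended} if it is infinite and has no non-trivial splitting over a finite group in which all peripheral subgroups are elliptic. The first result is the relative form of the Stallings--Dunwoody decomposition.

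\begin{theorem}[{\cite[Section 3.3]{GL17}, \cite[Proposition 3.4]{GL15}}]\label{SD}
The group $G$ acts cocompactly and without inversions on a tree with finite edge stabilizers, so that each peripheral subgroup fixes a vertex. Each infinite vertex stabilizer is finitely generated, hyperbolic relative to representatives of the peripheral subgroups it contains, and relatively one-ended.
\end{theorem}

A \emph{region} is a closed convex subset of $\mathbb H^2$ with non-empty interior, bounded by a possibly empty family of disjoint geodesic lines. The next theorem describes the canonical JSJ tree of Guirardel and Levitt. The group $M_\varphi$ acts on this tree because it is invariant under automorphisms that preserve $\PP$.

\begin{theorem}[{\cite[Sections 3.3 and 4]{GL15}}]\label{JSJ}
Suppose that $G\notin\PP$ is relatively one-ended and that $\varphi$ preserves $\PP$. Then $M=M_\varphi$ acts on a tree, possibly a point, on which $G$ acts cocompactly. The vertices are invariantly colored black and white, adjacent vertices have different colors, and the following hold.
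\begin{enumerate}
\item Edge stabilizers in $G$ are infinite. If $v$ is white, then $G_v$ is peripheral or two-ended, and $M_v=\Norm_M(G_v)$.
\item Let $v$ be black. Distinct edges at $v$ have distinct stabilizers in $G$. Let $\mathcal Q_v$ consist of these stabilizers and of the peripheral subgroups that fix $v$ but no edge. Then $G_v$ is finitely generated and hyperbolic relative to representatives of the finitely many $G_v$-conjugacy classes in $\mathcal Q_v$.
\item If $v$ is black, then either $M_v$ has finite image in $\Out(G_v)$, or $G_v$ acts properly and cocompactly by isometries on a region and $\mathcal Q_v$ is the set of stabilizers of the boundary lines.
\end{enumerate}
\end{theorem}

Finally we recall the structure of automorphisms of free products. We write $\F_k$ for the free group of rank $k\ge0$.

\begin{theorem}[\cite{DL,AGH}]\label{free}
Let $Q=A_1*\dots*A_p*\F_k$, where the $A_i$ are non-trivial and finitely generated and $p+k\ge2$. Let $\psi\in\mathrm{Aut}(Q)$ permute the conjugates of the $A_i$. After replacing $\psi$ by a positive power, there is a decomposition $Q=B_1*\dots*B_l*\F_{k'}$ with the following properties. The $B_j$ are non-trivial proper subgroups, each has $\psi$-invariant conjugacy class, each $A_i$ is conjugate into some $B_j$, and either
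\begin{enumerate}
\item $(l,k')$ is $(2,0)$ or $(1,1)$, and the action of $Q$ on the Bass--Serre tree of this one-edge splitting extends to $M_\psi$; or
\item $M_\psi$ is hyperbolic relative to the normalizers of $B_1,\dots,B_l$ together with finitely many mapping tori of infinite cyclic subgroups of $Q$.
\end{enumerate}
\end{theorem}

Here $\{B_j\}$ is a free factor system relative to which a power of $\psi$ is fully irreducible \cite[Lemma 1.4]{DL}. Case (1) is the sporadic case \cite[Section 3.1]{AGH}. In case (2), relative hyperbolicity is \cite[Corollary 2.3]{DL}, restated as \cite[Theorem 3.2]{AGH}. The peripheral subgroups are identified in \cite[Proposition 3.4]{AGH}, using \cite{GH}.

\section{Quadrilaterals with vertical sides}\label{quad}

Fix a gauge $f$. Note that $f(x)\ge x$, and that $f(y)\le f(x)/2$ whenever $1\le y\le x/2$.

\subsection{Tame groups}

\begin{definition}\label{tame}
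A group $\Gamma$ with a height function is \emph{$f$-tame}, or simply \emph{tame}, if it is finitely presented and the following holds. For any two words $s,s'$ representing vertical elements, there is $C$ such that every null word $w=s^a\,u\,s'^{\,b}\,u'$, with $a,b\in\Z$, satisfies
\begin{equation}\label{ineq}
\Area(w)\le C\,r\,f(Cn),\qquad\text{where } r=|u|+|u'|+1,\quad n=|a|+|b|+r.
\end{equation}
We call $w$ a \emph{quadrilateral} of \emph{width} $r$ and \emph{size} $n$, with \emph{vertical sides} $s^a$ and $s'^{\,b}$.
\end{definition}

\begin{remark}\label{rem}
(1) Any operation of cost at most $Cn$ is absorbed by the right side of \eqref{ineq}. So tameness does not depend on the finite presentation, and in verifying it we may replace $s$ and $s'$ by conjugates of non-zero powers. The condition is symmetric in $s$ and $s'$.

(2) Taking $a=b=0$ shows that a tame group has $\delta_\Gamma\preceq nf(n)$.

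(3) Since $h(w)=0$, we have $|ah(s)+bh(s')|\le Cr$. Hence $|a|\le Cr$ implies that $n$ is at most a constant multiple of $r$. For such quadrilaterals, \eqref{ineq} follows from $\delta_\Gamma\preceq nf(n)$.
\end{remark}

\begin{lemma}\label{transfer}
Let $\Gamma$ be finitely presented with $\delta_\Gamma\preceq nf(n)$, and let $S$ be an undistorted tame subgroup. Fix $g\in\Gamma$ and vertical elements $s\in S$ and $s'\in g^{-1}Sg$. Then \eqref{ineq} holds for all quadrilaterals in which $u$ represents an element of $Sg$.
\end{lemma}

\begin{proof}
Choose a presentation of $\Gamma$ containing one of $S$. The equation $s^a(ug^{-1})(gs'g^{-1})^b(gu')=1$ shows that $gu'\in S$. So $ug^{-1}$ and $gu'$ are represented by words $v$ and $v'$ of length at most $Cr$ in the generators of $S$. Replace $u$ by $vg$ and $u'$ by $g^{-1}v'$, at cost at most $Crf(Cr)$. At a further cost of $Cn$, replace $s^a$ and $gs'^{\,b}g^{-1}$ by powers of fixed words in the generators of $S$. The result is a quadrilateral in $S$ of width at most $Cr$ and size at most $Cn$.
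\end{proof}

\begin{lemma}\label{index}
Let $S$ have finite index in $\Gamma$. Then $S$ is tame if and only if $\Gamma$ is tame.
\end{lemma}

\begin{proof}
If either group is finitely presented, then both are and $\delta_S\simeq\delta_\Gamma$. Suppose that $S$ is tame. Replace $s$ and $s'$ by powers lying in the normal core of $S$, and apply Lemma~\ref{transfer} with $g$ running over coset representatives. The converse holds because a null word in the generators of $S$ satisfies $\Area_S(w)\le C\Area_\Gamma(w)+C|w|$.
\end{proof}

\subsection{Abelian-by-cyclic groups}

\begin{lemma}\label{nil}
Let $\Gamma=V\rtimes_A\Z$, where $V=\ker h$ is finitely generated free abelian and $(A-I)^c=0$ for some $c\ge1$. Then $\Gamma$ is $x^c$-tame. In particular, a finitely generated virtually abelian group is tame for every height function and every gauge.
\end{lemma}

\begin{proof}
We have $\delta_\Gamma\preceq n^{c+1}$. Pass to powers so that $h(s)=h(s')$. The two exponents of a quadrilateral then have sum at most $Cr$ in absolute value. We absorb the excess into $u'$, and invert both $s$ and $s'$ if necessary. By Remark~\ref{rem}(3), it remains to treat $w=s^{-a}us'^{\,a}u'$ with $a\ge r$.

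For $0\le i\le a$ put $g_i=s^{-i}us'^{\,i}$. Let $d=s^{-1}us'u^{-1}\in V$, and let $B$ be the automorphism $x\mapsto s^{-1}xs$ of $V$. Then $g_{i+1}g_i^{-1}=B^id$, so
\[D(i):=g_ig_0^{-1}=\sum_{l=0}^{i-1}B^ld=\sum_{m\ge0}\binom{i}{m+1}(B-I)^md.\]
In the notation of \eqref{box} we have $(B-I)W_j\subseteq W_{j+1}$. Therefore
\begin{equation}\label{poly}
\|D(i)_j-i\,d_j\|\le C\sum_{l<j}a^{j-l+1}\|d_l\|.
\end{equation}
The element $D(a)=u'^{-1}u^{-1}$ has length at most $r$, so $\|D(a)_j\|\le Cr^j\le Cra^{j-1}$. Taking $i=a$ in \eqref{poly} gives $\|d_j\|\le Cra^{j-2}$, by induction on $j$. Then \eqref{poly} gives $\|D(i)_j\|\le Cra^{j-1}$ for all $i$.

Let $\rho=a(r/a)^{1/c}$. We have $r\le\rho\le a$ and $ra^{j-1}\le\rho^j$ for $j\le c$. By \eqref{box}, every $g_i$ has length at most $C\rho$. Cut the quadrilateral along shortest words for those $g_i$ with $i$ divisible by $\lceil\rho\rceil$. This gives at most $2a/\rho$ loops, each of length at most $C\rho$. Hence $\Area(w)\le Ca\rho^c=Cra^c$.

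The last assertion follows from the case $A=I$, $c=1$ and Lemma~\ref{index}.
\end{proof}

\section{Operations on graphs of groups}\label{oper}

In this section we identify vertex groups that can be glued to tame groups without destroying tameness.

\subsection{Admissible pieces}

A \emph{piece} is a pair $(N,\E)$, where $N$ is a group with a height function and $\E$ is an $N$-set with finitely many orbits. Let $\Gamma$ have a height function. A \emph{bipartite $\Gamma$-tree} is a tree with a cocompact $\Gamma$-action and an invariant black and white coloring of the vertices, such that adjacent vertices have different colors and every vertex stabilizer contains a vertical element. The \emph{piece at} a black vertex $v$ consists of $\Gamma_v$ and the set of edges at $v$.

\begin{definition}\label{adm}
A piece $(N,\E)$ is \emph{admissible} if a group $\Gamma$ is tame whenever there is a bipartite $\Gamma$-tree with tame white vertex stabilizers and exactly one orbit of black vertices, at which the piece is isomorphic to $(N,\E)$.
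\end{definition}

For example, $(N,\emptyset)$ is admissible exactly when $N$ is tame. If $\E$ is one point, then $(N,\E)$ is admissible, because the tree has only one white vertex.

\begin{lemma}\label{ops}\leavevmode
\begin{enumerate}
\item If a bipartite $\Gamma$-tree has tame white vertex stabilizers and admissible pieces at all black vertices, then $\Gamma$ is tame.
\item If $(N^{(k)},\E)$ is admissible for some $k\ge1$, then so is $(N,\E)$.
\item Let $(N,\E)$ be a piece and $\theta\colon\E\to\E'$ an $N$-equivariant map. If $(N,\E')$ and all $(N_\epsilon,\theta^{-1}(\epsilon))$, $\epsilon\in\E'$, are admissible pieces, then $(N,\E)$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use induction on the number of orbits of black vertices. If there is none, the tree is a white vertex. Otherwise choose one orbit, and delete its vertices and their edges. Each remaining component is a bipartite tree for its stabilizer, with fewer orbits of black vertices, so this stabilizer is tame. Collapsing each component to a white vertex gives a tree to which Definition~\ref{adm} applies.

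For (2) and (3), let $T$ be a $\Gamma$-tree as in Definition~\ref{adm} for $(N,\E)$.

(2) The group $\Gamma^{(k)}$ acts on $T$ with piece $(N^{(k)},\E)$ at every black vertex. Its white vertex stabilizers are tame by Lemma~\ref{index}. So it is tame by (1), and hence so is $\Gamma$.

(3) Modify $T$ equivariantly. At a black vertex $v$ with piece $(N,\E)$, add for each $\epsilon\in\E'$ a new black vertex joined to $v$, and move the edges of $\theta^{-1}(\epsilon)$ from $v$ to this new vertex. If we delete the old black vertices and their edges, the components have tame stabilizers by (1). Collapsing these components to white vertices gives a tree as in Definition~\ref{adm} for $(N,\E')$.
\end{proof}

\subsection{Shortening of excursions}

\begin{definition}
A piece is \emph{basic} if it has the form $(H\times Z,\ \bigsqcup_{i=1}^mH/H_i)$. Here $H$ is finitely generated and hyperbolic relative to $H_1,\dots,H_m$, with $m\ge0$. The group $Z=\langle z\rangle$ is trivial or is generated by a vertical element, and it acts trivially on the cosets.
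\end{definition}

\begin{proposition}\label{comb}
Every basic piece is admissible.
\end{proposition}

The proof occupies this subsection. Let $T$ be a $\Gamma$-tree as in Definition~\ref{adm} for a basic piece. The quotient graph of groups has one black vertex $o$, with $\Gamma_o=H\times Z$. It has edges $e_1,\dots,e_m$, where $e_i$ runs from a white vertex $p(i)$ to $o$ and carries an embedding $\iota_i\colon H_i\times Z\to\Gamma_{p(i)}$. If $Z$ is trivial, then $z$ is the empty word and all its exponents below are $0$.

Take $Y_i$, $Y$ and $L$ from Lemma~\ref{RH}, and put $X_o=Y\cup\{z\}$. For each white vertex $p$ choose a finite presentation of $\Gamma_p$ whose alphabet $X_p$ contains a letter $\iota_i(y)$ whenever $p(i)=p$ and $y\in Y_i\cup\{z\}$. We generate $\Gamma$ by $X_o$, the $X_p$ and the $e_i$, and take the following relators:
\begin{itemize}
\item the relators of the groups $\Gamma_p$;
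\item the null words over $Y$ of length at most $L$, and $[y,z]$ for $y\in Y$;
\item $e_iye_i^{-1}\iota_i(y)^{-1}$ for $y\in Y_i\cup\{z\}$, and the $e_i$ in a fixed maximal tree.
\end{itemize}
A null word over $Y_i$ can be moved across $e_i$ at linear cost, and then filled in the tame group $\Gamma_{p(i)}$. By Lemma~\ref{RH}(2), every non-empty null word $w$ over $Y$ is therefore a consequence of these relators, with
\begin{equation}\label{horiz}
\Area(w)\le C|w|f(C|w|).
\end{equation}
In particular, we have a finite presentation of $\Gamma$.

A \emph{path word} is a word whose letters $e_i^{\pm1}$ trace a path in the quotient graph, and in which letters of $X_x$ are read only when this path is at the vertex $x$. The vertices of $T$ are the cosets $g\Gamma_x$. A prefix $w'$ ending at $x$ determines the vertex $w'\Gamma_x$, and these vertices form an edge path in $T$, which we call the \emph{track}.

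An \emph{excursion} is a path word $\xi=e_iwe_i^{-1}$ whose track returns to its initial white vertex at the end and not before. The first and last edges of the track are then the same edge $\epsilon_0$. Thus $w$ represents an element $cz^a$ with $c\in H_i$. We write $c$ as a shortest word over $Y_i$ and define
\[\nu(\xi)=\iota_i(c)\,\iota_i(z)^a.\]
This is a word over $X_{p(i)}$ representing the same element as $\xi$. A path word that starts at a white vertex $p$ and has closed track is uniquely a concatenation of letters of $X_p^{\pm1}$ and excursions.

We decompose $\xi$ as follows. Let $v$ be the black endpoint of $\epsilon_0$. Follow the track of $w$ until it first leaves $v$, along an edge $\epsilon_1$, and continue to its \emph{last} crossing of $\epsilon_1$, which brings it back to $v$. Repeat with the remainder of $w$. We obtain
\[w=u_0\,(e_{i_1}^{-1}w_1e_{i_1})\,u_1\cdots(e_{i_k}^{-1}w_ke_{i_k})\,u_k,\]
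where the $u_j$ are words over $X_o$ and the edges $\epsilon_0,\epsilon_1,\dots,\epsilon_k$ are distinct. The $j$-th bracket represents an element $c_jz^{a_j}$, where we write $c_j$ as a shortest word over $Y_{i_j}$. Each $w_j$ has closed track, so it is a concatenation of letters and excursions. These excursions are the \emph{children} of $\xi$. Put
\[\mu(\xi)=|\xi|-\sum_j|w_j|=2k+2+\sum_j|u_j|.\]
Project the equation $wz^{-a}c^{-1}=1$ to $H$. The cosets belonging to $c_1,\dots,c_k,c^{-1}$ correspond to the distinct edges $\epsilon_1,\dots,\epsilon_k,\epsilon_0$, so Lemma~\ref{RH}(1) applies. This gives the first inequality below, and the other two follow by applying $h$:
\begin{equation}\label{short}
|c|+\sum_j|c_j|\le C\mu(\xi),\qquad |a_j|\le C(|w_j|+|c_j|),\qquad |a|\le C|\xi|.
\end{equation}
In particular $|\nu(\xi)|\le C|\xi|$.

We allow a path word to have one \emph{marked block} $\sigma$, which is a subword consisting of a power of a vertical letter of some $X_p$ with $p$ white. If $\sigma$ lies in $\xi$, then it lies in some $w_j$. If it lies in none of the excursions of $w_j$, we count $\sigma$ itself as a child of $\xi$. If $\xi$ has no children, we give it the empty word as a child. For these degenerate children $\eta$ we set $\nu(\eta)=\eta$ and $\mu(\eta)=0$. Every child $\eta$ of $\xi$ satisfies
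\begin{equation}\label{mu}
\mu(\xi)\le|\xi|-|\eta|.
\end{equation}
A star on $\xi$ or $w_j$ means that each child $\eta$ in it has been replaced by $\nu(\eta)$.

\begin{lemma}\label{step}
There is $C_0\ge1$ such that, for every excursion $\xi$ and every child $\eta$ of $\xi$, the cost of replacing $\xi^*$ by $\nu(\xi)$ is at most
\[C_0\bigl(|\xi|-|\eta|+\mu(\eta)\bigr)f(C_0|\xi|).\]
\end{lemma}

\begin{proof}
Let $n=|\xi|$ and $d=|\xi|-|\eta|$. We first replace each $w_j^*$ by $\iota_{i_j}(c_jz^{a_j})$. This amounts to filling the null word
\[w_j^*\,\iota_{i_j}(z)^{-a_j}\,\iota_{i_j}(c_j)^{-1}\]
in the tame group $\Gamma_{p(i_j)}$. By \eqref{short} and \eqref{mu}, the words for which $w_j$ does not contain $\eta$ have total length at most $Cd$. So their total area is at most $Cdf(Cn)$.

If $w_j$ contains $\eta$, then up to cyclic permutation the word is a quadrilateral. Its vertical sides, either of which may be empty, are $\iota_{i_j}(z)^{-a_j}$ and the power with which $\nu(\eta)$ ends. By \eqref{short}, applied to $\xi$ and to its children, it has width at most $C(d+\mu(\eta))$ and size at most $Cn$. Only finitely many pairs of vertical letters occur, so its area is at most $C(d+\mu(\eta))f(Cn)$.

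Next, at most $Cn$ edge relators turn the word into
\[e_i\;u_0c_1z^{a_1}u_1\cdots c_kz^{a_k}u_k\;e_i^{-1}.\]
Between $e_i$ and $e_i^{-1}$ there are at most $Cd$ letters of $Y^{\pm1}$ and at most $Cn$ letters $z^{\pm1}$. Using at most $Cdn$ commutators we collect the latter into $z^a$. By \eqref{horiz}, the remaining word over $Y$ can be replaced by $c$ at cost at most $Cdf(Cd)$. Finally, at most $Cn$ edge relators turn $e_icz^ae_i^{-1}$ into $\nu(\xi)$.
\end{proof}

The first factor in Lemma~\ref{step} omits almost all the length of one child. We choose this to be a longest child, so that every other child is at most half as long as $\xi$. Let $|\xi|_0$ be the number of unmarked letters of $\xi$. Note that $\mu(\xi)\le|\xi|_0$.

\begin{lemma}\label{exc}
Let $\xi$ be an excursion that contains no marked block, or contains a marked block of length at least $|\xi|/2$. Then the cost of replacing $\xi$ by $\nu(\xi)$ is at most
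\[C_0\bigl(4|\xi|_0-\mu(\xi)\bigr)f(C_0|\xi|).\]
\end{lemma}

\begin{proof}
We use induction on $|\xi|$. Let $\eta$ be the child containing the marked block if there is one, and a longest child otherwise. Put $d=|\xi|-|\eta|=|\xi|_0-|\eta|_0$ and $\Lambda=C_0f(C_0|\xi|)$.

Replacing $\eta$ by $\nu(\eta)$ costs at most $(4|\eta|_0-\mu(\eta))\Lambda$. This holds by induction, or trivially if $\eta$ is degenerate. The other children are unmarked and have total length at most $d$. Each of them, say $\eta'$, has length at most $|\xi|/2$, so $C_0f(C_0|\eta'|)\le\Lambda/2$. By induction, replacing all of them costs at most $2d\Lambda$. By Lemma~\ref{step}, passing from $\xi^*$ to $\nu(\xi)$ costs at most $(d+\mu(\eta))\Lambda$. The total is
\[(4|\eta|_0+3d)\Lambda=(4|\xi|_0-d)\Lambda,\]
and $d\ge\mu(\xi)$ by \eqref{mu}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{comb}]
Fix vertical elements $s,s'\in\Gamma$.

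\emph{Step 1: adding white vertices.} Suppose that $s$ is elliptic in $T$ but no non-zero power of $s$ fixes a white vertex. After conjugation, $s=gz^k$ with $g\in H$, and $g$ is not conjugate into any $H_i$. Put $H_{m+1}=E(g)$ if $g$ has infinite order, and $H_{m+1}=1$ otherwise. Attach a white leaf to $o$, with vertex and edge group $H_{m+1}\times Z$. This group contains a non-zero power of $s$ and is tame by Lemma~\ref{nil}. The group $\Gamma$ is unchanged, and the new piece is basic by Lemma~\ref{RH}(4).

Do the same for $s'$. There is now at least one white vertex. By Remark~\ref{rem}(1), and by our freedom to choose the alphabets, we may assume that each of $s,s'$ is either hyperbolic in $T$ or a letter of some $X_p$ with $p$ white. Let $s^aus'^{\,b}u'$ be a quadrilateral of width $r$ and size $n$.

\emph{Step 2: both elements are elliptic.} Let $s\in X_p$. By inserting letters of the maximal tree into $u$ and $u'$, we make the quadrilateral a path word from $p$ to $p$. This costs at most $Cr$ and multiplies the width by a bounded factor; we still call the width $r$. Mark the block $s'^{\,b}$ if $|b|\ge r$, and mark nothing otherwise.

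The word $us'^{\,b}u'$ has closed track and at most $2r$ unmarked letters. It is a concatenation of letters of $X_p^{\pm1}$ and excursions, and Lemma~\ref{exc} applies to each of these excursions $\xi$. Replacing each $\xi$ by $\nu(\xi)$ costs at most $Crf(Cn)$ in total. By \eqref{short}, the resulting null word over $X_p$ consists of $s^a$, at most one other power of a vertical letter, of length at most $Cn$, and at most $Cr$ further letters. Tameness of $\Gamma_p$ gives \eqref{ineq}.

For $a=b=0$ this argument does not involve $s$ or $s'$. Hence $\delta_\Gamma\preceq nf(n)$ in all cases.

\emph{Step 3: one element is hyperbolic.} By symmetry, assume that $s$ is hyperbolic, with axis $\ell$. A segment of length $3$ in $T$ contains two edges at a black vertex. By Lemma~\ref{RH}(3), and since $h$ is injective on $Z$, its pointwise stabilizer meets $\ker h$ in a finite group. Up to the action of $s$ there are finitely many such segments in $\ell$. Let $q$ bound the orders of the corresponding finite groups.

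We claim that there is $D$ with the following property: if a conjugate $s''$ of $s'$ is hyperbolic and its axis meets $\ell$ in a segment longer than $D$, then its axis is $\ell$. Indeed, if the overlap is long enough in terms of $q$ and the translation lengths, then the commutators $s^{-j}s''^{-1}s^js''$, $0\le j\le q$, fix a common segment of length $3$ in $\ell$. They lie in $\ker h$, so two of them are equal. Thus $s''$ commutes with a non-zero power of $s$, which proves the claim.

Fix a vertex $x\in\ell$, and a vertex $x'$ that is fixed by $s'$ or lies on its axis $\ell'$. The vertices $s^ax$ and $x$ are at distance at least $|a|$ from each other. They are within $Cr$ of $s^aux'$ and $s^aus'^{\,b}x'=u'^{-1}x'$ respectively. If $s'$ is elliptic, the last two vertices coincide, so $|a|\le Cr$. If $s'$ is hyperbolic, they lie on $s^au\ell'$, and the claim shows that either $|a|\le Cr$ or $s^au\ell'=\ell$. By Remark~\ref{rem}(3), only the case $u\ell'=\ell$ remains.

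Let $S$ be the stabilizer of $\ell$. The elements taking $\ell'$ to $\ell$ form one coset $Sg$, and both $s$ and $gs'g^{-1}$ lie in $S$. A subgroup $S^+$ of index at most $2$ acts on $\ell$ by translations. Height and signed translation length define a homomorphism $S^+\to\Z^2$ with finite kernel. So $S$ is finitely generated and virtually abelian, hence tame. Both coordinates are bounded by a constant times the word length in $\Gamma$, so $S$ is undistorted. Lemma~\ref{transfer} completes the proof.
\end{proof}

\subsection{Three kinds of admissible pieces}

In this subsection $(N,\E)$ is a piece, and $K$ is the kernel of its height function.

\begin{lemma}\label{product}
Suppose that $K$ is finitely generated, has finitely many orbits in $\E$, and is hyperbolic relative to the stabilizers of orbit representatives. Suppose also that $N$ has finite image in $\Out(K)$. If $\E$ is finite, or if all stabilizers $K_\epsilon$ are infinite, then $(N,\E)$ is admissible.
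\end{lemma}

\begin{proof}
Some $z\in N$ with $h(z)>0$ centralizes $K$. If $K_\epsilon$ is infinite, then $\epsilon$ is its only fixed point by Lemma~\ref{RH}(3), so $z$ fixes $\epsilon$. If $\E$ is finite, replace $z$ by a power that acts trivially on $\E$. In both cases $N^{(h(z))}=K\times\langle z\rangle$ forms a basic piece with $\E$. Apply Proposition~\ref{comb} and Lemma~\ref{ops}(2).
\end{proof}

\begin{corollary}\label{cyclic}
Let $\Gamma$ act cocompactly on a tree with tame vertex stabilizers. If each edge stabilizer contains a vertical element and meets $\ker h$ in a finite group, then $\Gamma$ is tame.
\end{corollary}

\begin{proof}
Color the vertices white and add black midpoints to the edges. The pieces have finite $K$ and finite $\E$, so Lemmas~\ref{product} and~\ref{ops}(1) apply.
\end{proof}

\begin{lemma}\label{surface}
Suppose that $K$ acts properly and cocompactly by isometries on a region $\Omega$. Suppose that $\E$ is the set of stabilizers in $K$ of the boundary lines, with $N$ acting by conjugation. Then $(N,\E)$ is admissible.
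\end{lemma}

\begin{proof}
The group $K$ is finite-by-Fuchsian. So it has a torsion-free, orientation preserving subgroup $K_0$ of finite index, which we may take to be normal in $N$. Let $\Sigma=K_0\backslash\Omega$. Conjugation by $N$ permutes the boundary subgroups of $K_0$. By the Dehn--Nielsen--Baer theorem, it gives a homomorphism from $N/K_0$ to the extended mapping class group of the interior of $\Sigma$.

Since $N/K_0$ is finite-by-$\Z$, some vertical $z$ is central in it. Let $\tau$ be the mapping class of $z$, and let $\mathcal C$ be its canonical reduction system, realized by geodesics. After passing to a power, $\tau$ preserves the orientation and each component of $\Sigma\setminus\mathcal C$, and is trivial or pseudo-Anosov on each component \cite[Chapter 13]{FM}. The image of $N$ centralizes $\tau$, so it preserves $\mathcal C$ up to isotopy.

The lifts of $\mathcal C$ cut $\Omega$ into smaller regions. These lines and regions are determined by their stabilizers in $K_0$, which $N$ permutes by conjugation. Thus $N$ acts on their incidence tree $U$, in which we color the regions black and the lines white. The stabilizer of a line is a mapping torus of a two-ended group. It is virtually abelian, hence tame.

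Given a tree as in Definition~\ref{adm}, replace each black vertex by a copy of $U$, and attach each old edge to the region containing the corresponding boundary line. By Lemma~\ref{ops}(1), it suffices to show that $(N_R,\E_R)$ is admissible, where $R$ is one of the smaller regions and $\E_R$ is the set of its boundary lines. Choose $z_R\in zK_0$ preserving $R$, and let $K_1=K_0\cap K_R$.

Suppose that $\tau$ is trivial on the component covered by $R$. Then we can choose $z_R$ to centralize $K_1$. For $g\in K_R$, all the elements $g^{-1}z_R^jgz_R^{-j}$ lie in the centralizer of $K_1$ in $K_R$, which is finite. Since $K_R$ is finitely generated, a power of $z_R$ centralizes it. The stabilizers of the boundary lines form an almost malnormal family of two-ended subgroups of the hyperbolic group $K_R$, so $K_R$ is hyperbolic relative to them \cite[Theorem 7.11]{Bo}. Lemma~\ref{product} applies.

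Suppose that $\tau$ is pseudo-Anosov on this component. By Thurston's theorem \cite{Th}, $K_1\rtimes\langle z_R\rangle$ is a lattice in $\mathrm{Isom}(\mathbb H^3)$ whose maximal parabolic subgroups are the stabilizers of the lines in $\E_R$. It has finite index in $N_R$. By Mostow--Prasad rigidity, its action extends to a proper action of $N_R$, and $\E_R$ is identified with the set of parabolic fixed points. So $(N_R,\E_R)$ is a basic piece with $Z=1$.
\end{proof}

\begin{lemma}\label{freepiece}
Let $F$ be a finite normal subgroup of $N$. Suppose that $K/F=A_1*\dots*A_p*\F_k$, with the $A_i$ non-trivial and finitely generated. Suppose that $\E$ is the set of conjugates of the $A_i$ in $K/F$, with $N$ acting by conjugation. Then $(N,\E)$ is admissible.
\end{lemma}

\begin{proof}
We use induction on $p+k$. If $p+k\le1$, then either $\E$ is one point, or $\E$ is empty and $N$ is virtually abelian. Assume that $p+k\ge2$, and write $Q=K/F$ and $N/F=M_\psi$. By Lemma~\ref{ops}(2) we may replace $\psi$ by a power, so we have a decomposition as in Theorem~\ref{free}. Let $\E'$ be the set of conjugates of the $B_j$. Each member of $\E$ lies in a unique member of $\E'$, which defines an equivariant map $\theta\colon\E\to\E'$.

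A member of $\E$ either lies in $B_j$ or meets it trivially. By the Kurosh theorem, $B_j$ is the free product of a free group $\F_{k_j}$ and of $p_j$ members of $\E$, whose $B_j$-conjugates make up $\theta^{-1}(B_j)$. We have $\sum p_j=p$, and killing the $A_i$ shows that $k'+\sum k_j=k$. Since $B_j\ne Q$, it follows that $p_j+k_j<p+k$. The stabilizer of $B_j$ in $N$ meets $K$ in the preimage of $B_j$. So all the pieces $(N_\epsilon,\theta^{-1}(\epsilon))$ are admissible by induction. By Lemma~\ref{ops}(3), it remains to show that $(N,\E')$ is admissible.

In case (1) of Theorem~\ref{free}, $N$ acts on the Bass--Serre tree $U$, whose vertex set is $\E'$. Given a $\Gamma$-tree as in Definition~\ref{adm}, replace the star of each black vertex by a copy of $U$, identifying the vertex $\epsilon$ of $U$ with the white endpoint of the edge $\epsilon$. The vertices of the new tree are the old white vertices. Each edge stabilizer contains a vertical element and meets $\ker h$ in a conjugate of $F$. So $\Gamma$ is tame by Corollary~\ref{cyclic}.

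In case (2), since $F$ is finite, $N$ is hyperbolic relative to the preimages of the peripheral subgroups of $M_\psi$. This gives a basic piece $(N,\E'\sqcup\E'')$ with $Z=1$, in which the stabilizers of points of $\E''$ are virtually abelian and contain vertical elements. Apply Lemma~\ref{ops}(3) to the inclusion $\E'\to\E'\sqcup\E''$. Each fiber is a single point, or is empty with tame stabilizer.
\end{proof}

\section{Proof of the Main Theorem}\label{proofs}

We treat one-ended groups first, then splittings over finite groups, and then the general case. The gauge $f$ remains fixed.

\subsection{One-ended groups}

\begin{proposition}\label{oneend}
Let $G$ be finitely generated, hyperbolic relative to a finite family $\PP$ of infinite subgroups, and relatively one-ended. If $\varphi$ preserves $\PP$ and every $M_P$ is tame, then $M_\varphi$ is tame.
\end{proposition}

\begin{proof}
We may assume that $G\notin\PP$. Take the tree of Theorem~\ref{JSJ}. For each peripheral subgroup that fixes a black vertex $v$ but no edge, attach a white leaf to $v$. This gives a bipartite $M_\varphi$-tree in which the edges at a black vertex $v$ correspond equivariantly to the members of $\mathcal Q_v$. Each white vertex stabilizer is conjugate to some $M_P$ or is virtually abelian, so it is tame. Each piece is admissible by Lemma~\ref{product} or Lemma~\ref{surface}. Apply Lemma~\ref{ops}(1).
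\end{proof}

\subsection{Splittings over finite groups}

In the next proposition, the action of $G$ on the tree need not extend to $M$.

\begin{proposition}\label{finite}
Let $M$ have a height function with kernel $G$, and suppose that $\Norm_G(F)$ is finitely generated for every finite $F\le G$. Let $G$ act cocompactly and without inversions on a tree $T$ with finite edge stabilizers. Suppose that $M$ permutes the infinite vertex stabilizers by conjugation, and that their normalizers in $M$ are tame. Then $M$ is tame.
\end{proposition}

\begin{proof}
We use induction on the number of orbits of edges. Taking $F=1$ shows that $G$ is finitely generated. If $G$ fixes a vertex, then $M$ is tame by hypothesis or is virtually cyclic. Otherwise we may replace $T$ by its minimal invariant subtree, which contains all vertices with infinite stabilizer.

Let $q$ be the least order of an edge stabilizer. Collapse all edges whose stabilizers have order greater than $q$. The resulting tree $T'$ is minimal, and all its edge stabilizers have order $q$. A subgroup of order greater than $q$ fixes at most one vertex of $T'$. Call a vertex $v$ of $T'$ \emph{big} if $|G_v|>q$, and let $T_v$ be its preimage in $T$.

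\emph{Step 1: $M$ acts on the set of big vertices.} Let $v$ be big and $m\in M$. All vertex and edge stabilizers of $T_v$ have order greater than $q$. For a vertex $x$ of $T_v$, the group $mG_xm^{-1}$ is finite or is a vertex stabilizer of $T$. So it fixes a unique vertex of $T'$. Adjacent vertices $x$ give the same vertex of $T'$, because their stabilizers share a subgroup of order greater than $q$. Call this common vertex $v'$.

For $g\in G_v$, the group $mG_{gx}m^{-1}$ fixes both $v'$ and $mgm^{-1}v'$, so these are equal. Thus $mG_vm^{-1}\le G_{v'}$. The same argument for $m^{-1}$ gives $G_v\le m^{-1}G_{v'}m\le G_{v''}$ for some $v''$. This forces $v''=v$, so $mG_vm^{-1}=G_{v'}$. Hence $M$ acts on the big vertices, with $M_v=\Norm_M(G_v)$ and $M_v\cap G=G_v$.

\emph{Step 2: these groups $M_v$ are tame.} The action of $G_v$ on $T_v$ has fewer orbits of edges. Its infinite vertex stabilizers are the infinite vertex stabilizers of $T$ that lie in $G_v$. They are permuted by $M_v$, and their normalizers in $M$ lie in $M_v$. For finite $F\le G_v$, the group $\Norm_{G_v}(F)$ is a vertex stabilizer for the action of $\Norm_G(F)$ on $T'$. It is finitely generated, because $\Norm_G(F)$ is finitely generated and edge stabilizers are finite. So the induction hypothesis applies to $M_v$.

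\emph{Step 3: $M$ permutes the edge stabilizers of $T'$.} By Step 1, conjugation by $m\in M$ takes each vertex stabilizer of $T'$ to an elliptic subgroup. So there is a map $\alpha\colon T'\to T'$ with $\alpha(gx)=mgm^{-1}\alpha(x)$, sending vertices to vertices and edges to geodesic segments. It is onto by minimality. Thus each edge $e'$ lies in $\alpha(e)$ for some edge $e$, and $mG_em^{-1}\le G_{e'}$. Both groups have order $q$, so $m^{-1}G_{e'}m=G_e$.

\emph{Step 4: the tree of cylinders.} The fixed subtrees of the edge stabilizers partition the edges of $T'$, and two distinct such subtrees can meet only in a big vertex. Let $T_c$ have a black vertex for each subgroup $F$ that is an edge stabilizer of $T'$, a white vertex for each big vertex $v$, and an edge $(F,v)$ whenever $F\le G_v$. Then $T_c$ is a tree on which $G$ acts cocompactly; compare \cite{GL11}. By Steps 1 and 3, the action extends to $M$.

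The stabilizer in $G$ of the edge $(F,v)$ is $\Norm_{G_v}(F)$. Call the edge \emph{essential} if this group is larger than $F$. The finitely generated group $\Norm_G(F)/F$ acts cocompactly on the fixed subtree of $F$, with trivial edge stabilizers. So it is a free product $A_1*\dots*A_p*\F_k$, where the conjugates of the $A_i$ are the non-trivial vertex stabilizers. These correspond to the essential edges at $F$, equivariantly for $\Norm_M(F)$. By Lemma~\ref{freepiece}, the group $\Norm_M(F)$ and the essential edges at $F$ form an admissible piece.

Consider the components that remain when the inessential edges are removed from $T_c$. Their stabilizers in $M$ are tame, by Step 2 and Lemma~\ref{ops}(1). Collapse each component to a vertex. The remaining edges have finite stabilizers in $G$, so $M$ is tame by Corollary~\ref{cyclic}.
\end{proof}

\subsection{General case}

\begin{theorem}\label{technical}
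Let $G$ be finitely generated and hyperbolic relative to a finite, possibly empty, family $\PP$ of infinite subgroups. Suppose that finite subgroups of $G$ have finitely generated normalizers. If $\varphi$ preserves $\PP$ and every $M_P$ is $f$-tame, then $M_\varphi$ is $f$-tame. In particular $\delta_{M_\varphi}\preceq nf(n)$.
\end{theorem}

\begin{proof}
Let $M=M_\varphi$, and take the tree of Theorem~\ref{SD}. Let $G_v$ be an infinite vertex stabilizer and $m\in M$. The group $mG_vm^{-1}$ is one-ended relative to the peripheral subgroups it contains, so it fixes a vertex. An infinite subgroup fixes at most one vertex. Applying this also to $m^{-1}$, we see that $M$ permutes the infinite vertex stabilizers. It also follows that $\Norm_M(G_v)$ is a mapping torus of $G_v$, and that it contains the normalizer of each peripheral subgroup lying in $G_v$. So $\Norm_M(G_v)$ is tame by Proposition~\ref{oneend}, and $M$ is tame by Proposition~\ref{finite}.
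\end{proof}

Hyperbolic groups are biautomatic \cite{Ep}, and so are finitely generated groups that are hyperbolic relative to virtually abelian subgroups \cite{AC}. In a biautomatic group, centralizers of finite sets are finitely generated \cite{GS}. The centralizer of a finite subgroup has finite index in its normalizer, so these groups satisfy the hypothesis on normalizers.

\begin{proof}[Proof of Theorem~\ref{main}]
Theorem~\ref{technical}, with $\PP=\emptyset$ and $f(x)=x$, gives $\delta_{M_\varphi}\preceq n^2$. If $M_\varphi$ contains $\Z^2$, then it is not hyperbolic, so $\delta_{M_\varphi}\simeq n^2$. Otherwise it is hyperbolic by \cite[Corollary 5.3]{DKM}.
\end{proof}

\subsection{Relatively hyperbolic groups}

The lower bounds come from a fiberwise projection, an idea due to Mitra \cite{Mi}.

\begin{lemma}\label{lower}
If $\varphi$ preserves $\PP$ and $M_\varphi$ is finitely presented, then each $M_P$ is finitely presented and $\delta_{M_P}\preceq\delta_{M_\varphi}$.
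\end{lemma}

\begin{proof}
Replacing $\varphi$ by a power composed with an inner automorphism, we may assume that $\varphi(P)=P$ and $M_P=P\rtimes\langle t\rangle$. Let $\pi\colon G\to P$ be a closest point projection, and let $\gamma$ be a geodesic from $g$ to $\pi(g)$. A point of $\gamma$ within distance $R$ of $P$ is within distance $R$ of $\pi(g)$. Since $\varphi$ is bi-Lipschitz and preserves $P$, the image of $\gamma$ gives a uniform quasi-geodesic from $\varphi(g)$ to $P$ which is close to $P$ only near $\varphi(\pi(g))$. By Lemma~\ref{proj}, the distance from $\pi(\varphi(g))$ to $\varphi(\pi(g))$ is bounded independently of $g$.

Now $t^kg\cdot t=t^{k+1}\varphi(g)$, and $\pi$ is coarsely Lipschitz. So $t^kg\mapsto t^k\pi(g)$ is a Lipschitz retraction $M_\varphi\to M_P$. Applied to the vertices of a van Kampen diagram for a null word of $M_P$, it fills that word by the same number of loops of bounded length in $M_P$.
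\end{proof}

\begin{proof}[Proof of Theorem~\ref{abelian}]
Each $M_P$ is virtually $\Z^k\rtimes_A\Z$ with $k\ge1$. Suppose first that all eigenvalues of all these matrices are roots of unity, and let $c$ be the size of the largest Jordan block that occurs. Then $\max_P\delta_{M_P}\simeq n^{c+1}$. By Lemmas~\ref{index} and~\ref{nil}, every $M_P$ is $x^c$-tame. So $\delta_{M_\varphi}\preceq n^{c+1}$ by Theorem~\ref{technical}.

Otherwise $\max_P\delta_{M_P}\simeq e^n$. A group with Dehn function $\preceq f$ is $f$-tame, directly from Definition~\ref{tame}. So Theorem~\ref{technical}, with $f(x)=e^x$, gives $\delta_{M_\varphi}\preceq ne^n\simeq e^n$. In both cases Lemma~\ref{lower} gives the reverse inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
(1) Each $M_P$ is $f$-tame, as just noted. Apply Theorem~\ref{technical} and Lemma~\ref{lower}.

(2) Let $V$ be the additive group of polynomials of degree at most $2$ in $\Z[x,y]$. Let $J=V\rtimes\Z^2$, where conjugation by the generators $t$ and $t'$ of $\Z^2$ performs the substitutions $x\mapsto x+1$ and $y\mapsto y+1$. This is a lattice in the jet group $J^2(\mathbb R^2)$, so $\delta_J\simeq n^2$ by a theorem of Young \cite{Y}. Put $P=V\rtimes\langle t'\rangle$ and $G=P*\langle b\rangle$. Let $\varphi$ fix $b$ and act on $P$ as conjugation by $t$. Then $M_P=J$.

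For a large integer $n$ and $0\le i\le n$, put
\[g_i=\varphi^i(x^2-nx)=x^2+(2i-n)x+i(i-n).\]
We generate $J$ by $t$ and generators of $P$. By \eqref{box}, the length of $\alpha x^2+\beta x+\gamma$ in $J$ is comparable to $|\alpha|+|\beta|^{1/2}+|\gamma|^{1/3}$. So $g_0$ and $g_n$ are represented by words $u$ and $u'$ of length at most $C\sqrt n$. For $n/3\le i\le2n/3$, the element $g_i$ has length at least $n^{2/3}/C$ in $J$, and hence in $P$. With $k=\lceil\sqrt n\rceil$, the word
\[w=t^{-n}(ub)^k\,t^n\,(u'b)^{-k}\]
is null in $M_\varphi$ and has length at most $Cn$.

In a van Kampen diagram for $w$, each boundary $t$-edge is joined by a $t$-corridor to another at the same height. Along $(ub)^k$ and $(u'b)^{-k}$ the height varies by at most $C\sqrt n$. So for each $i$ between $n/3$ and $2n/3$ there is a corridor from the side $t^{-n}$ to the side $t^n$, one side of which represents $(g_ib)^k$. This element has length at least $kn^{2/3}/C$ in the free product $G$. Distinct corridors share no cells, so $\Area(w)\ge n^{13/6}/C$.
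\end{proof}

\end{document}
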